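\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbf G}
\newcommand{\ep}{\varepsilon}

\title{On the continuity of differentiable actions of $\SL_2(\Q)$\\ and other groups of rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjectural non-linear version of the Borel--Tits theorem predicts that differentiable actions of the rational points of a simple algebraic group come from actions of its real points. We show that every action of $\SL_2(\Q)$ by $C^{1+\theta}$ diffeomorphisms of a closed manifold, of any dimension, extends to a continuous action of $\SL_2(\R)$. The same is true for every split, simply connected, almost simple group. For non-split groups, and for $S$-arithmetic groups with sufficiently many primes, it is true up to finite index and up to a covering of the real group. No invariant measure is assumed. Property~(T) is replaced by a spectral gap theorem for Hilbert bundles of subexponential dimension growth.
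\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $d\geq1$. A $C^r$ action of a group $\Gamma$ on $M$ is a homomorphism $\rho:\Gamma\to\Diff^r(M)$; nothing is assumed about how $\rho(\gamma)$ depends on $\gamma$. We are mainly concerned with $\Gamma=\G(\Q)$, where $\G$ is an absolutely almost simple, simply connected algebraic group over $\Q$. The first example is $\SL_2(\Q)$. Every action of the Lie group $\G(\R)$ restricts to $\Gamma$, and the question is whether $\Gamma$ has other actions.

For linear representations there are essentially no others, by theorems of Borel and Tits \cite{BT} and Margulis \cite{Ma}. For actions by homeomorphisms there are many: Gonen Cohen \cite{GC2} constructed uncountably many discontinuous actions of $\SL_n(\Q)$ on the sphere $S^{n-1}$, for each $n\geq2$. In the same paper he conjectured that every $C^1$ action of $\G(\Q)$ extends, up to finite index, to a continuous homomorphism $\G(\R)\to\Diff^1(M)$.

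This conjecture belongs to the Zimmer program, and the known results require $d$ to be small. Morris and Zimmer \cite{MoZi} proved that smooth volume-preserving actions of $\SL_n(\Q)$ are trivial when $d<n$. For $n\geq3$ and $d=n-1$, the $C^{1+\theta}$ actions are classified as a consequence of \cite{BRW2}; see \cite{GC2}, which also reports on some anisotropic groups in low dimension. For lattices in $p$-adic groups of higher rank, rigidity is known when $d$ is below the rank \cite{GC1}, and for split groups below a quadratic function of the rank \cite{Quad}.

The results on $p$-adic lattices follow the scheme of Brown, Fisher and Hurtado \cite{BFH}. One first proves that derivatives grow subexponentially, which uses the bound on $d$. One then constructs an invariant Riemannian metric, which uses strong property~(T). We keep this scheme, but $d$ is now arbitrary and the groups $\SL_2(\Q_p)$ do not have property~(T), so both steps need new proofs. They will come from the fact that the groups attached to different primes commute.

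\section{Main results}

Fix an embedding $\G\subset\SL_m$ over $\Q$ and a set $S$ of primes, finite or infinite. Put $\Gamma=\G(\Z[1/p:p\in S])$, so that $\Gamma=\G(\Q)$ when $S$ consists of all primes. A prime $p$ is \emph{isotropic} if $\G(\Q_p)$ is not compact. All but finitely many primes are isotropic, and for $\SL_n$ all of them are. We assume throughout:
\begin{enumerate}[label={\rm(H)},ref={\rm(H)}]
\item\label{H} The set $S$ contains at least $d+2$ isotropic primes.
\end{enumerate}
For $\G(\Q)$ this is no restriction on $M$. We embed $M$ in a Euclidean space and give it the induced Riemannian metric. The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{The induced action}\label{sec:induced}

For a prime $p$ write $H_p=\SL_2(\Q_p)$, $J_p=\SL_2(\Z_p)$ and
\[
a_p=\begin{pmatrix}p&0\\0&p^{-1}\end{pmatrix},\qquad
u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
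u^-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
Set $|g|=k$ if $g\in J_pa_p^kJ_p$ with $k\geq 0$. Let $m_p$ be the average of the $J_p$-bi-invariant probability measures on $J_p$ and on $J_pa_pJ_p$. In a unitary representation of $H_p$, the operator $T_p=\int h\,dm_p(h)$ is a positive contraction, and
\begin{equation}\label{eq:dirichlet}
\langle(1-T_p)\xi,\xi\rangle=\frac12\int\|h\xi-\xi\|^2\,dm_p(h).
\end{equation}
Its fixed vectors are the $H_p$-invariant vectors.

Let $G_\infty=\G(\R)$, let $G_f$ be the restricted product of the groups $\G(\Q_p)$ for $p\in S$, and let $G=G_\infty\times G_f$. We refer to \cite{PR} for the standard arithmetic facts which follow. The group $\Gamma$ is a lattice in $G$, and it is dense in the connected group $G_\infty$. We give $Y=G/\Gamma$ its invariant probability measure.

For each isotropic $p\in S$ choose a non-trivial algebraic homomorphism $H_p\to\G(\Q_p)$, through which $H_p$ will act. For almost all $p$ the group $\G$ is quasi-split over $\Z_p$, and we take this homomorphism to be defined over $\Z_p$. There is then a compact open subgroup $K=\prod K_p$ of $G_f$ such that $K_p$ contains the image of $J_p$ if $p$ is isotropic, and $K_p=\G(\Q_p)$ otherwise. It acts freely on $Y$.

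Write $G_f$ as a finite disjoint union of double cosets $Kg_i\Gamma$. Let $\mathcal D_i\subset G_\infty$ be a Borel set of representatives of smallest norm modulo the arithmetic group $\Gamma\cap g_i^{-1}Kg_i$. We identify $Y$ with the fundamental domain $\bigcup_i\mathcal D_i\times Kg_i$; compact subsets of $Y$ are then relatively compact in $G$. Define $\alpha:G\times Y\to\Gamma$ by requiring that $gy\,\alpha(g,y)^{-1}$ lie in this domain. Then
\[
\alpha(gg',y)=\alpha(g,g'y)\alpha(g',y),\qquad \alpha(\kappa,y)=1\quad(\kappa\in K).
\]
An action $\rho$ of $\Gamma$ on $M$ induces the action $g(y,x)=(gy,\rho(\alpha(g,y))x)$ of $G$ on $X=Y\times M$.

We need two known facts. A \emph{length} on $\Gamma$ is a symmetric subadditive function $\ell:\Gamma\to[0,\infty)$.
\begin{enumerate}[label={\rm(F\arabic*)},ref={\rm(F\arabic*)}]
\item\label{F1} For each isotropic $p\in S$, the operator $T_p$ has norm less than $1$ on the space $L^2_0(Y)$ of functions of mean zero.
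\item\label{F2} For each length $\ell$ and each $g\in G_f$, the function $\ell(\alpha(g,\cdot))$ lies in $L^s(Y)$ for all $s<\infty$.
\end{enumerate}
The first comes from Clozel's theorem \cite{Cl}: a tensor power of the representation of $\G(\Q_p)$ on $L^2_0(Y)$ is tempered (see \cite[Sec.~3]{GMO}). This property passes to the non-amenable group $H_p$.

For the second, note that $\alpha(g,\cdot)$ takes its values in finitely many cosets of $\G(\Z)$. By \cite{LMR}, word length in $\G(\Z[1/pq])$ is comparable to distance in the ambient group when $p,q$ are distinct isotropic primes. Hence $\ell(\alpha(g,y))\leq C(1+\log\|y_\infty\|+\log\|(gy)_\infty\|)$, and $\log\|y_\infty\|$ has moments of all orders by reduction theory.

\subsection{A spectral gap without property (T)}

Let $q\neq r$ be primes, and let $H=H_q\times H_r$ act on a standard probability space $B$, preserving the measure. We say that $B$ has \emph{gap} $\lambda>0$ if $T_q$ and $T_r$ both have norm at most $1-\lambda$ on $L^2_0(B)$. A \emph{bundle} over $B$ is a measurable field of separable Hilbert spaces $V_b$, together with a cocycle of unitary maps $V_b\to V_{hb}$. The group $H$ acts unitarily on its $L^2$ sections. Real bundles are complexified when necessary.

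A section $\xi$ is \emph{thin along $q$} if, for every $\ep>0$ and all large $k$, there is a measurable field $P$ of orthogonal projections $P_b$ of $V_b$ such that
\begin{equation}\label{eq:thin}
\operatorname{rank}P_b\leq e^{\ep k},\qquad \|(1-P)g\xi\|\leq\ep\quad\text{for all }g\in H_q\text{ with }|g|\leq k.
\end{equation}
The bundle is \emph{thin} if all its $L^2$ sections are thin along $q$ and along $r$. Thin sections form a closed subspace, so it is enough to test a total family. Bundles of finite rank are thin. Thinness passes to orthogonal sums, to invariant sub-bundles (project the range of $P$), and to tensor products (test products of bounded sections).

\begin{thm}\label{thm:1}
Consider a thin bundle over a space with gap $\lambda$.
\begin{enumerate}[label={\rm(\roman*)}]
\item The groups $H_q$ and $H_r$ have the same invariant $L^2$ sections. On the orthogonal complement of these sections, $T_q$ and $T_r$ have norm at most $1-\lambda/2$.
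\item The bundle is an orthogonal sum of invariant sub-bundles of finite rank.
\end{enumerate}
\end{thm}

Other spectral gap substitutes for property~(T) in products of groups appear in \cite{BGL,MY,SSG}, with applications such as the Stuck--Zimmer conjecture and property~$(\tau)$. We do not use those results. The point of thinness is that it can be read from the growth of derivatives.

\subsection{Growth of derivatives in the $p$-adic directions}

Derivatives may well grow exponentially with word length, as they do for the action of $\SL_2(\Z[1/p])$ on the real projective line. The next result shows that only the real place can be responsible for this.

\begin{thm}\label{thm:2}
Assume \ref{H}, and let $\rho$ be a $C^1$ action of $\Gamma$ on $M$. For every isotropic $p\in S$,
\[
\int_Y\log\|D\rho(\alpha(a_p^k,y))\|_\infty\,dy=o(k).
\]
\end{thm}

\subsection{Extension to the real group in all dimensions}

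Together, Theorems \ref{thm:1} and \ref{thm:2} lead to our main result.

\begin{thm}\label{thm:3}
Assume \ref{H}, and let $\rho$ be a $C^{1+\theta}$ action of $\Gamma$ on $M$, where $0<\theta<1$.
\begin{enumerate}[label={\rm(\roman*)}]
\item There are a subgroup $\Gamma'$ of finite index in $\Gamma$ and a continuous homomorphism $\widetilde\rho$ from the universal cover of $\G(\R)$ to $\Diff^1(M)$, such that every $\gamma\in\Gamma'$ has a lift $\widetilde\gamma$ with $\rho(\gamma)=\widetilde\rho(\widetilde\gamma)$.
\item If $\G$ is split and $\Gamma=\G(\Q)$, for instance if $\Gamma=\SL_n(\Q)$ with $n\geq2$, then $\rho$ itself extends to a continuous homomorphism $\G(\R)\to\Diff^1(M)$.
\end{enumerate}
If $\Gamma=\G(\Q)$ and $\rho$ is $C^\infty$, then these Lie group actions are $C^\infty$.
\end{thm}

For $C^{1+\theta}$ actions, the conjecture of \cite{GC2} therefore holds as stated whenever $\G$ is split or $\G(\R)$ is simply connected (for example compact). For all other $\G$ it holds up to a covering. We do not remove the covering in those cases, and we do not obtain the extension for actions which are only $C^1$.

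As an illustration, suppose that $M$ has no non-trivial circle action, as is the case for closed hyperbolic manifolds. Since $\mathrm{SO}(2)$ normally generates $\SL_2(\R)$, every $C^{1+\theta}$ action of $\SL_2(\Q)$ on $M$ is then trivial.

\section{Proof of Theorem~\ref{thm:1}}

Part (i) follows from the inequality
\begin{equation}\label{eq:key}
\langle(1-T_r)\xi,\xi\rangle\geq\lambda/2
\end{equation}
for unit sections $\xi$ orthogonal to the $H_q$-invariant ones. Indeed, this orthogonal complement is stable under $H_r$, so \eqref{eq:key} shows that $H_r$-invariant sections are $H_q$-invariant. It then suffices to exchange $q$ and $r$.

To prove \eqref{eq:key} we form, in each fibre, the Gram operator of many translates of $\xi$ by $H_q$. Its square root is as close to being $H_r$-invariant as $\xi$ is. On the other hand, thinness will show that it is far from constant.

Let $U_k=u(q^{-k}\Z_q)$, with its Haar probability measure. Define Hilbert--Schmidt operators
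\[
A_b^\xi:V_b\to L^2(U_k),\quad (A^\xi_bv)(g)=\langle v,(g\xi)(b)\rangle,\qquad S_b^\xi=\bigl(A_b^\xi (A_b^{\xi})^*\bigr)^{1/2}.
\]
We drop the superscript when it is $\xi$. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, $\int\|S_b\|_2^2\,db=\int\|A_b\|_2^2\,db=1$. An element $h\in H_r$ commutes with $U_k$ and is unitary on fibres, so $S_b^{h\xi}=S_{h^{-1}b}$. The inequality $\bigl\||A|-|A'|\bigr\|_2\leq\sqrt2\,\|A-A'\|_2$ of Araki and Yamagami \cite{AY}, applied to the adjoints, gives
\[
\int\|S_{h^{-1}b}-S_b\|_2^2\,db\leq2\|h\xi-\xi\|^2.
\]
Put $\overline S=\int S_b\,db$. Using \eqref{eq:dirichlet} and the gap of $B$ for each matrix entry of $S_b$, we get
\begin{equation}\label{eq:variance}
\lambda\int\|S_b-\overline S\|_2^2\,db\leq2\langle(1-T_r)\xi,\xi\rangle.
\end{equation}

Let $\sigma$ be the spectral measure of $\xi$ for the group $u(\Q_q)$, whose dual we identify with $\Q_q$. It has no atom at $0$, since $u(\Q_q)$-invariant vectors are $H_q$-invariant by Mautner's lemma. The maximal spectral type of the representation is invariant under multiplication by squares, and the non-zero orbits of this action are open. Hence $\sigma$ is absolutely continuous.

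The operator $R=\int S_b^2\,db$ has kernel $\langle g'\xi,g\xi\rangle$ on $U_k\times U_k$. Its eigenvalues are therefore the $\sigma$-masses of the cosets of $q^k\Z_q$. Fix $\ep<\log q$. By absolute continuity, the sum $\beta_k$ of the $\lfloor e^{\ep k}\rfloor$ largest eigenvalues tends to $0$ as $k\to\infty$.

Take $P$ as in \eqref{eq:thin}, and let $\Pi_b$ be the projection onto the range of $A_bP_b$. Then
\[
\|(1-\Pi_b)S_b\|_2=\|(1-\Pi_b)A_b\|_2\leq\|A_b(1-P_b)\|_2,
\]
and the last expression has norm at most $\ep$ in $L^2(B)$. Moreover, by convexity,
\[
\|\Pi_b\overline S\|_2^2\leq\int\|\Pi_bS_{b'}\|_2^2\,db'=\tr(\Pi_bR)\leq\beta_k.
\]
Writing $S_b=(1-\Pi_b)S_b+\Pi_b\overline S+\Pi_b(S_b-\overline S)$, we obtain
\[
1\leq\ep+\sqrt{\beta_k}+\Bigl(\int\|S_b-\overline S\|_2^2\,db\Bigr)^{1/2}.
\]
Insert \eqref{eq:variance}, then let $k\to\infty$ and $\ep\to0$. This proves \eqref{eq:key}.

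For (ii), it is enough to find a non-zero invariant sub-bundle of finite rank in any non-zero thin bundle $V$. By ergodicity almost all fibres are non-zero. Choose a section $\xi$ with $\|\xi(b)\|=1$, and let $\omega(b)$ be the projection onto $\xi(b)$. This is a section of the thin bundle $V\otimes\overline V$ of Hilbert--Schmidt operators. With $P$ as in \eqref{eq:thin},
\[
e^{\ep k/2}\|T_q^k\omega\|\geq\langle T_q^k\omega,P\rangle=\int\|Pg\xi\|^2\,dm_q^{*k}(g)\geq1-\ep^2.
\]
So $T_q^k\omega$ does not tend to $0$ exponentially fast. By (i), it converges to a non-zero $H$-invariant field of positive Hilbert--Schmidt operators. Their top eigenspaces form the required sub-bundle. \qed

\section{Proof of Theorem~\ref{thm:2}}

Fix a set $S_0\subset S$ of $d+2$ isotropic primes containing $p$. Let $A\simeq\Z^{S_0}$ be the group generated by the $a_q$, $q\in S_0$. We argue by contradiction, in three steps.
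\begin{enumerate}
\item If the theorem fails, there is an $A$-invariant measure on $X$ for which $a_p$ has a non-zero Lyapunov exponent along $M$.
\item Since there are only $d$ exponents, this measure is invariant under $H_q\times H_r$ for two other primes $q,r$, and these have zero exponents.
\item An argument of ``no small subgroups'' type transfers both properties to the prime $p$.
\end{enumerate}

Call a probability measure on $X$ \emph{admissible} if it projects to the invariant measure of $Y$. For $z=(y,x)$ write $Dg(z)=D_x\rho(\alpha(g,y))$. If $b\in A$ preserves an admissible measure $\mu$, set
\[
\Lambda_\mu(b)=\lim_{k\to\infty}\frac1k\int\log\max\bigl(\|Db^k\|,\|(Db^k)^{-1}\|\bigr)\,d\mu.
\]
The integrals are finite by \ref{F2}. If $\mu$ is $A$-invariant and ergodic, the Oseledets theorem for commuting transformations \cite{BRW1} gives linear forms $\lambda_1,\ldots,\lambda_d$ on $\R^{S_0}$ such that $\Lambda_\mu=\max_i|\lambda_i|$. Thus $\Lambda_\mu$ extends to a seminorm on $\R^{S_0}$, whose kernel has dimension at least $2$.

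The second and third steps rest on the following lemmas.

\begin{lem}\label{lem:inv}
Let $\mu$ be admissible, $A$-invariant and ergodic. If $\Lambda_\mu(t)=0$ for some $t\in\R^{S_0}$ with $t_q\neq0$, then $\mu$ is $H_q$-invariant.
\end{lem}

\begin{lem}\label{lem:nss}
Let $p,q,r\in S_0$ be distinct and let $H=H_q\times H_r$. Let $\eta$ be admissible, $H$-invariant and ergodic, with $\Lambda_\eta(a_q)=\Lambda_\eta(a_r)=0$. Then:
\begin{itemize}
\item $H$ preserves a measurable field of Euclidean norms on the spaces $T_xM$, defined for $\eta$-almost every $(y,x)$;
\item $\eta$ is invariant under the subgroups $u(p^j\Z_p)$ and $u^-(p^j\Z_p)$ of $H_p$, for some $j$.
\end{itemize}
\end{lem}

Let us first deduce the theorem. If it fails, subadditivity gives $\chi>0$ such that the integral in the statement is at least $\chi k$ for all $k$. The group $A$ acts on $Y\times T^1M$, where $T^1M$ is the unit tangent bundle. Put $\Phi_b(y,v)=\log|D\rho(\alpha(b,y))v|$. The probability measures on $Y\times T^1M$ which project to the measure of $Y$ form a convex set. It is compact for the weak topology defined by $L^1(Y;C(T^1M))$, a space which contains each $\Phi_b$.

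Choose measurably a unit vector $v_k(y)$ at which $\|D\rho(\alpha(a_p^k,y))\|_\infty$ is attained. Average the images of the measure $\delta_{v_k(y)}\,dy$ under $1,a_p,\ldots,a_p^{k-1}$. Any limit point as $k\to\infty$ is $a_p$-invariant and gives $\Phi_{a_p}$ an integral at least $\chi$. The measures with these two properties form a compact convex set, which is stable under $A$ because
\[
\Phi_{a_p}\circ b-\Phi_{a_p}=\Phi_b\circ a_p-\Phi_b.
\]
By the Markov--Kakutani theorem one of them is $A$-invariant. The group $A$ is ergodic on $Y$, by \ref{F1} and Mautner's lemma. Projecting a suitable ergodic component to $X$, we thus get an admissible, $A$-invariant, ergodic measure $\mu$ with $\Lambda_\mu(a_p)\geq\chi$.

At least two coordinates, say $t_q$ and $t_r$, do not vanish identically on $\ker\Lambda_\mu$. By Lemma~\ref{lem:inv}, $\mu$ is invariant under $H=H_q\times H_r$. The Weyl element of $J_q$ preserves $\mu$, has trivial cocycle, inverts $a_q$ and commutes with the other generators of $A$. So $\Lambda_\mu$ is invariant under $t_q\mapsto-t_q$, and its kernel contains the $q$-th basis vector. Hence $\Lambda_\mu(a_q)=0$, and likewise $\Lambda_\mu(a_r)=0$. In particular $q$ and $r$ differ from $p$.

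Almost every $H$-ergodic component $\eta$ of $\mu$ satisfies the hypotheses of Lemma~\ref{lem:nss}. Let $j(\eta)\in\Z\cup\{-\infty\}$ be the infimum of the $j$ such that $u(p^j\Z_p)$ preserves $\eta$. The element $a_p$ commutes with $H$, so it preserves the distribution of $\eta$. Since $j(a_p\eta)=j(\eta)+2$, we must have $j(\eta)=-\infty$ almost surely. The same argument applies to $u^-$, so almost every $\eta$ is $H_p$-invariant.

For such an $\eta$, let $W$ be the space of $H$-invariant measurable fields of quadratic forms on the spaces $T_xM$. Inner products of such fields, computed with the invariant norm, are constant by ergodicity. So $W$ has finite dimension. The group $H_p$ acts linearly on $W$. The action of $J_p$ is continuous for convergence in measure, hence continuous. As $\GL(W)$ has no small subgroups, the kernel of the action is an open normal subgroup of $H_p$, and is therefore all of $H_p$.

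Consequently $a_p$ preserves a measurable field of norms, and the functions $\log\|(Da_p^{k})^{\pm1}\|$ are bounded in probability. Kingman's theorem gives $\Lambda_\eta(a_p)=0$. Integrating over $\eta$ we find $\Lambda_\mu(a_p)=0$, a contradiction. This proves Theorem~\ref{thm:2}, given the two lemmas.

Lemma~\ref{lem:inv} is a form of the invariance principle of Ledrappier \cite{Le} and Avila and Viana \cite{AV}, which is used for a similar purpose in \cite{BDZ,GC1}. We include a proof because our cocycle is unbounded.

\begin{proof}[Proof of Lemma~\ref{lem:inv}]
We prove invariance under $u(\Q_q)$; for $u^-(\Q_q)$, replace $a_q$ by its inverse. Let $\mu^j$ be the average of $\mu$ over $U^j=u(q^{2j}\Z_q)$. An element $b\in A$ with $q$-coordinate $n>0$ sends $\mu^j$ to $\mu^{j+n}$, and $\mu^n\leq q^{2n}\mu^0$. Put
\[
I=\int\log\frac{d\mu^1}{d\mu^0}\,d\mu^1\geq0.
\]
If $I=0$, then all the $\mu^j$ coincide. They converge to $\mu$ as $j\to\infty$, so $\mu$ is invariant as required. The density $d\mu^{j+1}/d\mu^j$ is $U^{j+1}$-invariant, and the chain rule gives $\int\log(d\mu^n/d\mu^0)\,d\mu^n=nI$. We will show that
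\begin{equation}\label{eq:entropy}
nI\leq d\int\log^+\|D(b^{-1})\|\,d\mu.
\end{equation}
Applied to the powers of $b$, this gives $nI\leq d\,\Lambda_\mu(b)$. By homogeneity and continuity, $t_qI\leq d\,\Lambda_\mu(t)$ whenever $t_q>0$, and the lemma follows.

For probability measures $\nu,\nu'$ on $M$ and $\delta>0$, we have
\begin{equation}\label{eq:cover}
\int\frac{\nu'(B(x,\delta))}{\nu(B(x,\delta))}\,d\nu(x)\leq C,
\end{equation}
with $C$ depending only on $M$. This follows from Fubini's theorem, since a closed ball of radius $\delta$ is a union of boundedly many sets of diameter at most $\delta$.

Disintegrate $\mu^j$ over $Y$. For $z=(y,x)$ and $j\geq0$, put $\phi^j_z(s)=-\log\mu^j_y(B(x,e^{-s}))$. This is non-negative and non-decreasing in $s$. It is $U^j$-invariant in $z$, so it has the same distribution under $\mu$ as under $\mu^j$. Taking for $\nu'$ the normalised volume in \eqref{eq:cover}, we get
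\begin{equation}\label{eq:tail}
\int e^{\phi^0_z(s)}\,d\mu(z)\leq Ce^{ds}\qquad(s\geq0).
\end{equation}
By the Besicovitch differentiation theorem, $\phi^0_z(s)-\phi^n_z(s)$ tends $\mu^n$-almost everywhere to $\log(d\mu^n/d\mu^0)$. These differences are bounded above, and their negative parts are uniformly integrable by \eqref{eq:cover}. They are also $U^n$-invariant, so
\begin{equation}\label{eq:limit}
\lim_{s\to\infty}\int\bigl(\phi^0_z(s)-\phi^n_z(s)\bigr)\,d\mu(z)=nI.
\end{equation}

Fix $s_0\geq 0$. Let $f=\rho(\alpha(b^{-1},y))$ and $\beta(z)=\log^+\sup_{B(x,e^{-s_0})}\|Df\|$. For $s\geq s_0$, the map $f$ sends $B(x,e^{-s})$ into $B(fx,e^{\beta(z)-s})$. It also sends $\mu^n_y$ to $\mu^0_{b^{-1}y}$. Hence $\phi^n_z(s)\geq\phi^0_{b^{-1}z}(s-\beta(z))$. Since $b$ preserves $\mu$, we obtain for $s_1>s_0$
\begin{align*}
\int_{s_0}^{s_1}\!\!\int\bigl(\phi^0_z(s)-\phi^n_z(s)\bigr)\,d\mu\,ds
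&\leq\int\!\!\int_{s_0}^{s_1}\bigl(\phi^0_{b^{-1}z}(s)-\phi^0_{b^{-1}z}(s-\beta(z))\bigr)\,ds\,d\mu\\
&\leq\int\beta(z)\,\phi^0_{b^{-1}z}(s_1)\,d\mu.
\end{align*}
By \eqref{eq:tail} the functions $(\phi^0_z(s_1)-d\,s_1)^+$ are bounded in $L^2(\mu)$, and $\beta\in L^2(\mu)$ by \ref{F2}. Dividing by $s_1$ and using \eqref{eq:limit}, we get $nI\leq d\int\beta\,d\mu$. Letting $s_0\to\infty$ gives \eqref{eq:entropy}.
\end{proof}

The proof of Lemma~\ref{lem:nss} ends with a measurable version of a classical estimate: if $f$ is $C^1$-close to the identity, then $f^n(x)-x$ is close to $n(f(x)-x)$; see \cite[Ch.~5]{MZ} and \cite[Lem.~1]{EHR}. The passage through discrete spectrum has an antecedent in Zimmer's work on Kazhdan groups \cite{Zi91}.

\begin{proof}[Proof of Lemma~\ref{lem:nss}]
We treat $u$, the case of $u^-$ being identical. Let $Y_0=u(\Z_p)\backslash Y$, an $H$-space which has a gap by \ref{F1}. Write $Y=Y_0\times\Z_p$ measurably. Then $H$ acts on the second coordinate by translations, and $\alpha(h,y)$ depends only on the first coordinate $y_0$ of $y$.

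\smallskip\noindent\emph{Compactness.}
View $L^2(X,\eta)$ as the space of sections of a bundle over $Y_0$. We claim that this bundle is thin. Fix $\ep,\delta>0$. Since $\Lambda_\eta(a_q)=0$, there are $n\geq1$ and $\delta'>0$ such that
\[
\beta(y,x)=\log^+\sup_{B(x,\delta')}\|D\rho(\alpha(a_q^n,y))\|
\]
has integral at most $\delta n$. For large $k$, Markov's inequality gives $\sum_{0\leq i<k/n}\beta(a_q^{in}z)\leq\ep k/2$ outside a set of measure $3\delta/\ep$. For such $z=(y,x)$, induction on $i\leq k/n$ shows that $\rho(\alpha(a_q^{in},y))$ maps $B(x,e^{-\ep k})$ into the ball of radius $e^{-\ep k/2}\leq\delta'$ around the image of $x$.

The Lipschitz constants of the fewer than $n$ remaining steps are bounded in probability, and $J_q$ preserves $\eta$ and has trivial cocycle. As $\delta$ is arbitrary, the diameter of $\rho(\alpha(g,y))B(x,e^{-\ep k})$ tends to $0$ in measure, uniformly over $g\in H_q$ with $|g|\leq k$.

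Now consider $\xi=F(y_0)\varphi(t)f(x)$, with $F$ bounded, $\varphi$ a character of $\Z_p$ and $f$ continuous. Partition $M$ into $O(e^{d\ep k})$ sets of diameter at most $e^{-\ep k}$. By the above, each $g\xi$ with $|g|\leq k$ is within $o(1)$ of a section which, in every fibre, is $\varphi$ times a function constant on these sets. The same holds for $r$, and the claim follows.

By Theorem~\ref{thm:1}, the space $(X,\eta)$ has a gap, and it has relatively discrete spectrum over $Y_0$. By Zimmer's structure theorem \cite[Thm.~4.3]{Zi76}, it is then a factor of an ergodic skew product $Z=Y_0\times\mathcal C$ with compact group fibre $\mathcal C$. The group $\mathcal C$ acts on $Z$ on the right, preserving the measure and commuting with $H$. By the Peter--Weyl theorem $L^2(Z)$ is thin over $Y_0$, so $Z$ also has a gap.

\smallskip\noindent\emph{The invariant norm.}
Over $(X,\eta)$, consider the bundle whose fibre is the $L^2$ space of the set of frames of $T_xM$, with the Haar measure of $\GL_d(\R)$. In a measurable orthonormal trivialisation, $g$ acts by left translation by the matrix $Dg$. For $g\in H_q$ or $H_r$ with $|g|\leq k$, this matrix and its inverse have norm at most $e^{\ep k}$, outside a set of measure $o(1)$. The set of such matrices is covered by $O(e^{C\ep k})$ left translates of any given neighbourhood of the identity. So this bundle is thin.

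By Theorem~\ref{thm:1} it has a non-zero invariant sub-bundle of finite rank. The mean of the squared moduli of an orthonormal basis is an invariant field of probability densities on frames. Push it to the space of Euclidean norms on $T_xM$, which is a Hadamard manifold. Take the least integer $R$ such that some closed ball of radius $R$ has mass greater than $1/2$. The centres of such balls form a bounded set, and its circumcentre is an invariant measurable norm, denoted by $\|\cdot\|$ below.

\smallskip\noindent\emph{No small subgroups.}
Write the factor map $Z\to X$ as $z\mapsto(y(z),x(z))$. For $\kappa\in\mathcal C$ there is a unique $\tau\in\Z_p$ with $y(z\kappa)=u(\tau)y(z)$. It is $H$-invariant as a function of $z$, so it depends only on $\kappa$. This defines a continuous homomorphism $\tau:\mathcal C\to\Z_p$, which is onto because $\eta$ is admissible.

The closed abelian group generated by a preimage of $1$ still maps onto $\Z_p$. The dual of $\Z_p$ is divisible, so this surjection has a continuous homomorphic section $t\mapsto\kappa_t$. Using the embedding of $M$, define
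\[
v_j(z)=x(z\kappa_{p^j})-x(z).
\]
Then $v_j\to0$ in measure, and
\begin{equation}\label{eq:telescope}
v_{j+1}(z)=\sum_{i=0}^{p-1}v_j(z\kappa_{ip^j}).
\end{equation}
An element $h\in H$ moves $x(z)$ and $x(z\kappa_{p^j})$ by the same diffeomorphism, so the set $\{v_j=0\}$ is $H$-invariant. If it is conull for some $j$, then $u(p^j)$ preserves $\eta$. So does the closed group $u(p^j\Z_p)$ which it generates, and we are done.

Suppose instead that every $v_j$ is non-zero almost everywhere. Let $w_j(z)$ be the orthogonal projection of $v_j(z)$ onto $T_{x(z)}M$. Since the action is $C^1$, for each $h\in H$ we have
\begin{equation}\label{eq:almost}
\frac{|v_j-w_j|}{|v_j|}\to0,\qquad\frac{\|w_j\circ h-Dh\,w_j\|}{\|w_j\|}\to0\qquad\text{in measure.}
\end{equation}
Here and below we ignore the sets $\{w_j=0\}$, whose measure tends to $0$. Let $\delta_j$ be a median of $\|w_j\|$. Then $\delta_j>0$ for large $j$, and $\delta_j\to0$.

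By \eqref{eq:almost}, the bounded functions $\arctan\log(\|w_j\|/\delta_j)$ are asymptotically invariant. As $Z$ has a gap, they are asymptotically constant. They have median $0$, so $\|w_j\|/\delta_j\to1$ in measure. Next, the unit sections $w_j/\|w_j\|$ are asymptotically invariant in a bundle of rank $d$ over $Z$. By Theorem~\ref{thm:1}(i) there are invariant sections $e_j$, with $\|e_j\|\to1$, such that
\[
v_j/\delta_j-e_j\to0\quad\text{in measure.}
\]
By ergodicity the $e_j$ stay in a bounded subset of a space of dimension at most $d$. Since $\kappa_{ip^j}\to1$, it follows that $e_j(z\kappa_{ip^j})-e_j(z)\to0$ in measure. Now \eqref{eq:telescope} gives $v_{j+1}/\delta_j-p\,e_j\to0$ in measure, and therefore $\delta_{j+1}/\delta_j\to p$. This contradicts $\delta_j\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:3}}

Let $\ell(\gamma)$ be the logarithm of the larger of the operator norms of $\rho(\gamma)$ and $\rho(\gamma)^{-1}$, acting by composition on $C^{1+\theta}(M)$. This is a length. Up to additive and multiplicative constants, it is the logarithm of the larger of the $C^{1+\theta}$ norms of these two diffeomorphisms. We first make Theorem~\ref{thm:2} uniform.

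\begin{lem}\label{lem:uniform}
For every isotropic $p\in S$ and every compact set $\Omega\subset Y$,
\[
\sup\{\ell(\alpha(g,y)):g\in H_p,\ |g|\leq k,\ y\in\Omega,\ gy\in\Omega\}=o(k).
\]
\end{lem}

\begin{proof}
Put $F_g=\ell(\alpha(g,\cdot))$. We begin with the average of this function. Write $f_k=\rho(\alpha(a_p^k,y))$ and $\beta_k=f_kf_{k-1}^{-1}$. Since $a_p^{-k}\in J_pa_p^kJ_p$, Theorem~\ref{thm:2} also bounds the inverses $f_k^{-1}$. Kingman's theorem then gives $\|Df_k^{\pm1}\|_\infty=e^{o(k)}$ for almost every $y$. By \ref{F2} and Birkhoff's theorem, the $C^{1+\theta}$ norms of $\beta_k^{\pm1}$ are also $e^{o(k)}$.

View derivatives as matrices on the ambient Euclidean space, vanishing on the normal directions. The chain rule bounds the H\"older seminorm:
\[
[Df_k]_\theta\leq C\sum_{j=1}^k\|D(f_kf_j^{-1})\|_\infty\,[D\beta_j]_\theta\,\|Df_{j-1}\|_\infty^{1+\theta}=e^{o(k)},
\]
and similarly for $f_k^{-1}$. The $L^1$ convergence in Kingman's theorem now gives, for every isotropic $p\in S$,
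\begin{equation}\label{eq:mean}
\max_{g\in H_p,\,|g|\leq k}\int_YF_g\,dy=o(k).
\end{equation}

Take $g$ and $y$ as in the statement. The group $K'=K\cap g^{-1}Kg$ has index at most $C^k$ in $K$, and differs from $K$ only at $p$. Fix a compact neighbourhood $W$ of $1$ in $G_\infty$. Let $\nu$ be the image of the normalised Haar measure of $W\times K'$ under $w\mapsto wy$. For such $w$ we have $gwg^{-1}\in W\times K$ and
\[
\alpha(g,wy)=\alpha(gwg^{-1},gy)\,\alpha(g,y)\,\alpha(w,y)^{-1}.
\]
The outer factors lie in a finite set depending only on $\Omega$ and $W$. Hence $F_g(y)\leq\int F_g\,d\nu+C$. By compactness of $\Omega$, the $K_p$-averages of $\nu$ and of $g\nu$ have densities at most $C$, and $\nu$ has density at most $C^{k+1}$.

Choose another isotropic prime $q\in S$. An element $h\in H_q$ commutes with $K_p$ and with $g$. So $F_h$ is $K_p$-invariant, and $F_g\leq F_h\circ g+F_g\circ h+F_h$. Integrate this inequality against $\nu$, and over $h$ against $m_q^{*j}$. By \ref{F1},
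\[
\int F_g\,d\nu\leq2C\max_{|h|\leq j}\int_YF_h\,dy+\int_YF_g\,dy+e^{-cj}\,C^{k+1}\|F_g\|_{L^2}.
\]
By \ref{F2} and subadditivity, $\|F_g\|_{L^2}\leq Ck$. Take for $j$ a sufficiently large fixed multiple of $k$. The last term is then bounded, and the other two are $o(k)$ by \eqref{eq:mean}.
\end{proof}

The main step is the following lemma, in which Theorem~\ref{thm:1} plays the part of strong property~(T).

\begin{lem}\label{lem:metric}
There is a measurable map $Q$ from $G_\infty$ to the set of H\"older continuous Riemannian metrics on $M$, with the uniform topology, such that $Q(t\gamma^{-1})=\rho(\gamma)_*Q(t)$ for all $\gamma\in\Gamma$ and almost all $t$.
\end{lem}

\begin{proof}
The group $\Gamma$ acts on $T^*M$ and preserves the Liouville measure. We thus have a bundle over $Y$ with fibre $L^2(T^*M)$, on which $G_f$ acts by $(g\xi)(gy)=\alpha(g,y)\xi(y)$.

For $R\geq 1$, call a function on $T^*M$ \emph{$R$-tame} if it vanishes on covectors of norm greater than $R$ and has $\theta$-H\"older norm at most $R$. Working in finitely many local trivialisations, one checks the following.
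\begin{enumerate}[label={\rm(\alph*)}]
\item For fixed $\psi\in C_c^\infty(T^*M)$, the function $\gamma\psi$ is $Ce^{C\ell(\gamma)}$-tame.
\item The $R$-tame functions lie within $L^2$ distance $1/R$ of a space of step functions of dimension at most $CR^C$.
\item An $R$-tame function $f$ satisfies $\|f\|_\infty\leq CR^C\|f\|_{L^2}^{c}$. Indeed, $|f|\geq\|f\|_\infty/2$ on a ball of radius $(\|f\|_\infty/2R)^{1/\theta}$.
\end{enumerate}
By Lemma~\ref{lem:uniform}, (a) and (b), the sections $1_\Omega(y)\psi$ with $\Omega$ compact are thin along every isotropic prime in $S$. To see this, discard the points $y$ outside a large compact set; they contribute little because the fibre norms are bounded. So the bundle is thin for every pair of such primes.

Take $\xi=1_\Omega\psi$, where $\Omega$ is compact, $K$-invariant and of positive measure, and $\psi\geq0$ equals $1$ on the zero section. Fix an isotropic $p\in S$ and put $\xi_k=T_p^k\xi$. By Theorem~\ref{thm:1}(i), $\xi_k$ converges exponentially fast in $L^2$ to a section $\xi_\infty$, which is invariant under $H_q$ for every isotropic $q\in S$. By the Howe--Moore theorem \cite{HM}, $H_q$-invariant vectors are $\G(\Q_q)$-invariant. In particular $\xi_\infty$ is the projection of $\xi$ onto the $\G(\Q_p)$-invariant vectors, and is thus $K$-invariant. It is therefore $G_f$-invariant.

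For each $y$, the function $\xi_k(y)$ is $e^{o(k)}$-tame, by (a) and Lemma~\ref{lem:uniform}. For almost every $y$, the Borel--Cantelli lemma shows that $\xi_{k+1}(y)-\xi_k(y)$ decays exponentially in $L^2(T^*M)$. By (c), it also decays exponentially in the uniform norm. So $\Psi=\xi_\infty(y)$ is continuous and non-negative. On the zero section it equals $\lim T_p^k1_\Omega(y)$, which is the measure of $\Omega$. Define
\[
Q(y)_x(v)=\frac{\int_{T^*_xM}\Psi(x,\zeta)\,\zeta(v)^2\,d\zeta}{\int_{T^*_xM}\Psi(x,\zeta)\,d\zeta},\qquad v\in T_xM.
\]
With $\xi_k(y)$ in place of $\Psi$, both integrals have $\theta$-H\"older norm $e^{o(k)}$. They converge uniformly at an exponential rate, because the supports grow subexponentially. By interpolation they converge in $C^{\theta/2}$. Hence $Q(y)$ is a H\"older continuous Riemannian metric.

The formula does not depend on the normalisation of $d\zeta$, so $Q(gy)=\rho(\alpha(g,y))_*Q(y)$ for $g\in G_f$. Extend $Q$ from the fundamental domain to $G$ by $Q(y\gamma^{-1})=\rho(\gamma)_*Q(y)$. The extension is left $G_f$-invariant, so it agrees almost everywhere with a function on $G_\infty$.
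\end{proof}

We can now prove the theorem. There is a set $E\subset G_\infty$ of positive measure on which the metrics $Q(t)$ are uniformly equivalent to the given one. By Steinhaus's theorem, $E\cap E\gamma$ has positive measure for all $\gamma$ in some neighbourhood of $1$. For such $\gamma\in\Gamma$, the maps $\rho(\gamma)$ are therefore uniformly bi-Lipschitz.

Identify $\Gamma$ with the graph of $\rho$, and let $L$ be its closure in $G_\infty\times\Homeo(M)$. By the Arzel\`a--Ascoli theorem, $L$ is locally compact and the projection $L\to G_\infty$ is proper. This projection is onto since $\Gamma$ is dense. Denote its compact kernel by $N$.

Let $(g,f)=\lim(\gamma_j,\rho(\gamma_j))$ be an element of $L$. Along a subsequence, $Q(t\gamma_j^{-1})\to Q(tg^{-1})$ for almost every $t$. So $f$ is a distance-preserving homeomorphism from $(M,Q(t))$ to $(M,Q(tg^{-1}))$. Such a map between H\"older continuous metrics is a $C^1$ diffeomorphism \cite{Ta}.

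We now use two classical theorems on a locally compact group acting continuously by $C^1$ diffeomorphisms of a connected manifold \cite[Secs.~5.1--5.2]{MZ}. The derivatives are jointly continuous, and the group is a Lie group if the action is faithful. Thus $L\to\Diff^1(M)$ is continuous, and $N$ is a compact Lie group. So $L$ is a Lie group with finitely many components, and $\Gamma_0=\Gamma\cap L^0$ has finite index in $\Gamma$ and is dense in $L^0$. The Lie algebra of $L$ is a direct sum of ideals $\mathfrak g\oplus\mathfrak n$, where $\mathfrak g$ is that of $G_\infty$ and $\mathfrak n$ is that of $N$.

We apply two theorems of Margulis, which hold for finite or infinite $S$ as soon as the $S$-rank is at least $2$ \cite[Ch.~VIII]{Ma}. First, a homomorphism from $\Gamma_0$ to an absolutely simple adjoint real group, with Zariski dense image, is the restriction of an algebraic homomorphism of $\G$. Second, non-central normal subgroups of $\Gamma$ have finite index.

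If $\mathfrak n$ were not abelian, $L^0$ would map onto $G_\infty\times\mathcal C$ for some compact simple adjoint group $\mathcal C$. The image of $\Gamma_0$ would be dense, whereas by the first theorem it lies in the graph of a continuous map. So $\mathfrak n$ is central, and $[L^0,L^0]$ is the image of the universal cover of $G_\infty$. It contains $\Gamma'=[\Gamma_0,\Gamma_0]$, which has finite index by the second theorem. This proves (i).

In case (ii), $\Gamma$ is generated by its root subgroups $x_\beta(\Q)$. These are divisible, so $\Gamma$ has no proper subgroup of finite index, and $L$ is connected. The group $N$ acts trivially on $\mathfrak g\oplus\mathfrak n$ and is therefore central. Hence the commutator of two elements of $L$ is a continuous function of their images in $G_\infty$. The identity
\[
x_\beta(3t)=[\beta^\vee(2),x_\beta(t)]
\]
shows that $\rho$ is continuous on each root subgroup. It is then continuous on each group $\beta^\vee(\Q^\times)$, because $\beta^\vee(s)=w_\beta(s)w_\beta(1)^{-1}$ with $w_\beta(s)=x_\beta(s)x_{-\beta}(-1/s)x_\beta(s)$. The coordinates of the big Bruhat cell are regular functions defined over $\Q$, so $\rho$ is continuous at the identity. Thus $N$ is trivial, and $L$ is the graph of the required extension.

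Finally, let $\Gamma=\G(\Q)$ and let $\rho$ be $C^\infty$. We have shown that $\rho$ maps the subsets of $\Gamma$ which are bounded in $G_\infty$ to relatively compact subsets of $\Diff^1(M)$. Since \ref{H} holds in every dimension, the same is true of the induced action on the sphere bundle of $TM\oplus\R$. This gives relative compactness in $\Diff^2(M)$, and by iteration in every $\Diff^j(M)$. So $L$ acts by $C^\infty$ diffeomorphisms, and the action is smooth by \cite[Secs.~5.1--5.2]{MZ}. \qed

\begin{thebibliography}{99}\small

\bibitem{AY} H. Araki and S. Yamagami. An inequality for Hilbert--Schmidt norm. \emph{Comm. Math. Phys.} 81 (1981).

\bibitem{AV} A. Avila and M. Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181 (2010).

\bibitem{BGL} U. Bader, T. Gelander and A. Levit. Spectral gap for products and a strong normal subgroup theorem. arXiv:2411.07033.

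\bibitem{BT} A. Borel and J. Tits. Homomorphismes ``abstraits'' de groupes alg\'ebriques simples. \emph{Ann. of Math.} 97 (1973).

\bibitem{BDZ} A. Brown, D. Damjanovi\'c and Z. Zhang. $C^1$ actions on manifolds by lattices in Lie groups. \emph{Compos. Math.} 158 (2022).

\bibitem{BFH} A. Brown, D. Fisher and S. Hurtado. Zimmer's conjecture: subexponential growth, measure rigidity, and strong property~(T). \emph{Ann. of Math.} 196 (2022).

\bibitem{BRW1} A. Brown, F. Rodriguez Hertz and Z. Wang. Smooth ergodic theory of $\Z^d$-actions. \emph{J. Mod. Dyn.} 19 (2023).

\bibitem{BRW2} A. Brown, F. Rodriguez Hertz and Z. Wang. Boundary actions by higher-rank lattices. Preprint, 2024.

\bibitem{Cl} L. Clozel. D\'emonstration de la conjecture $\tau$. \emph{Invent. Math.} 151 (2003).

\bibitem{EHR} A. Elvey Price, E. Humbert and K. Raschel. On the finiteness of the group associated with weighted walks in multidimensional orthants. Preprint, 2025.

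\bibitem{GC1} S. Gonen Cohen. Actions of lattices in $p$-adic and $S$-arithmetic groups on manifolds. arXiv:2607.00697.

\bibitem{GC2} S. Gonen Cohen. Discontinuous actions of rational special linear groups on manifolds. arXiv:2610.15653.

\bibitem{GMO} A. Gorodnik, F. Maucourant and H. Oh. Manin's and Peyre's conjectures on rational points and adelic mixing. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).

\bibitem{HM} R. Howe and C. Moore. Asymptotic properties of unitary representations. \emph{J. Funct. Anal.} 32 (1979).

\bibitem{Le} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov exponents}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan. The word and Riemannian metrics on lattices of semisimple groups. \emph{Publ. Math. IH\'ES} 91 (2000).

\bibitem{MY} S. Machado and Y. Yifrach. Local spectral gap and the Stuck--Zimmer conjecture. arXiv:2609.39424.

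\bibitem{Ma} G. A. Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem{MZ} D. Montgomery and L. Zippin. \emph{Topological transformation groups}. Interscience, 1955.

\bibitem{MoZi} D. W. Morris and R. J. Zimmer. $\SL(n,\Q)$ has no volume-preserving actions on $(n-1)$-dimensional compact manifolds. 2012.

\bibitem{PR} V. Platonov and A. Rapinchuk. \emph{Algebraic groups and number theory}. Academic Press, 1994.

\bibitem{Ta} M. Taylor. Existence and regularity of isometries. \emph{Trans. Amer. Math. Soc.} 358 (2006).

\bibitem{Zi76} R. J. Zimmer. Extensions of ergodic group actions. \emph{Illinois J. Math.} 20 (1976).

\bibitem{Zi91} R. J. Zimmer. Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups. \emph{Israel J. Math.} 75 (1991).

\bibitem{Quad} Rigidity of actions of lattices in split $p$-adic groups and a derivative growth gap. arXiv:2612.45370.

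\bibitem{SSG} On the strong spectral gap conjecture. arXiv:2612.46985.

\end{thebibliography}
\end{document}
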